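# Zero-measure spectrum is generic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency, a generic continuous function on the circle generates a quasi-periodic Schrödinger operator whose spectrum has zero Lebesgue measure. The spectrum of a generic bounded potential on $\mathbb Z$ also has zero Lebesgue measure. The first result proves a conjecture raised by Avila, Damanik and Zhang. The second answers a question of Avila and Damanik and implies their theorem that pure point spectrum is generic.

## 1. Introduction

For a bounded $V:\mathbb Z\to\mathbb R$, let
$$(H_V\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),$$
and write $\sigma(V)$ for the spectrum. Given a homeomorphism $T$ of a compact space $\Omega$ and a real function $f\in C(\Omega)$, put
$$f_\omega(n)=f(T^n\omega),\qquad \Sigma(f)=\overline{\textstyle\bigcup_\omega\sigma(f_\omega)}.$$
If $T$ is minimal, then $\sigma(f_\omega)=\Sigma(f)$ for all $\omega$, and this set has no isolated points. "Generic" means on a dense $G_\delta$ set in the uniform norm. Lebesgue measure is denoted by $|\cdot|$.

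**Theorem 1.** *Let $\alpha$ be any irrational number, and let $T\theta=\theta+\alpha$ on $\mathbb T=\mathbb R/\mathbb Z$. For generic $f\in C(\mathbb T)$, the spectrum $\Sigma(f)$ is a Cantor set of zero Lebesgue measure.*

**Theorem 2.** *(a) For generic $V\in\ell^\infty(\mathbb Z)$, we have $|\sigma(V)|=0$.*

*(b) Let $T$ be any homeomorphism without periodic points of a Cantor set $\Omega$. For generic $f\in C(\Omega)$, we have $|\Sigma(f)|=0$.*

### Previous results

In the setting of Theorem 1, it was known that generically there is no absolutely continuous spectrum [AD05], the spectrum is a Cantor set [ABD], and the density of states measure is singular [ADZ]. The conjecture that the spectrum generically has zero measure is raised in [ADZ]. It is recorded as open in [AD26, Remark 1.7].

Zero measure was known for the critical almost Mathieu operator [L, AK], where it is lost under any change of the modulus of the coupling. It was also known for many discontinuous step functions [DL, CDFG]. On Cantor sets, generic zero measure was known for odometers [A], and it follows from [DL] for subshifts satisfying Boshernitzan's condition.

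For generic $V\in\ell^\infty(\mathbb Z)$, Avila and Damanik [AD26] proved that the essential spectrum is a Cantor set carrying no spectral measure, so that $H_V$ has pure point spectrum. They asked whether this Cantor set has zero Lebesgue measure.

Theorem 2(a) answers that question, and it also reproves generic pure point spectrum. Indeed, suppose $|\sigma(V)|=0$. By spectral averaging, after almost every change of $V(0),V(1)$ the essential spectrum carries no spectral measure. This property is therefore dense, and it is a $G_\delta$ property [AD26, §2].

We do not treat translations of higher-dimensional tori.

### Method

For Theorem 2, we localize the eigenfunctions and then move the eigenvalues, one class at a time, onto finer and finer grids.

Theorem 1 is harder because the circle is connected. We can approximate $f$ by a step function with small spectrum. But when the jumps are filled in, eigenvalues sweep across the gaps and restore the lost measure. We stop this motion in three stages.

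1. We perturb the step function so that each cluster of its spectrum ends in a short band on which waves propagate without reflection (§4).
2. Far from the jumps, we raise the potential by a constant $c$ on a very long interval. This creates a cavity for energies in the shifted bands. A small adjustment inside the cavity cancels the phase shift caused by the jumps, so the eigenvalues in those bands hardly move. Successive cavities with decreasing $c$ clear the gaps (§5).
3. The cavities are built so that they can be moved along the lattice without enlarging the spectrum. This lets us encode them in a continuous function on the circle (§6).

## 2. Tools

Potentials on subintervals of $\mathbb Z$ carry Dirichlet boundary conditions. We write
$$S^\eta=S+[-\eta,\eta],\qquad A(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},$$
and $G(x,y)$ for the entries of $(H_V-E)^{-1}$.

**(P1)** If $a\le V-V'\le b$, then $\sigma(V)\subset\sigma(V')+[a,b]$. In particular, the measure of the spectrum is upper semicontinuous. To prove either theorem, it therefore suffices to make this measure arbitrarily small by arbitrarily small perturbations.

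**(P2) Locality.** Let $S$ be closed. Suppose every window of $R$ consecutive sites of $V$ is $\eta$-close to a window of some potential with spectrum in $S$, with any ends of the domains matching. Then $\sigma(V)\subset S^{\eta+O(R^{-1/2})}$.

To see this, multiply an approximate eigenvector by the indicators of all intervals of length $R-2$, and sum the squared errors. One of the truncations has relative error $O(R^{-1/2})$.

**(P3) Combes–Thomas.** A bound on $\|(H_V-E)^{-1}\|$ gives exponential decay of $G(x,y)$, with constants depending only on that bound.

**(P4) Markers.** A Cantor system without periodic points has, for every $M$, a clopen set visited by every orbit with gaps $M$ or $M+1$. This follows from Krieger's marker lemma by subdividing long gaps.

**(P5) Random potentials.** On a finite interval $J$, add independent uniform variables in $[-\varepsilon,\varepsilon]$ to a fixed potential $V$. The normalized eigenvectors satisfy the Kunz–Souillard bound [KS, DKS]
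$$\mathbb E\sum_k|\psi_k(x)\psi_k(y)|\le Ce^{-\gamma|x-y|}.$$
By Minami's estimate [M, CGK], the probability that an interval $I$ contains at least two eigenvalues is at most $C(|I|\,\#J)^2$. The constants $C,\gamma>0$ depend only on $\varepsilon$ and a bound for $\|V\|_\infty$.

**(P6) Malleable words** [AD26, Theorem 3.1]. For each $N$ there are a length $n$ and a dense set of words $\mathsf w\in\mathbb R^n$ with the following property. For all distinct real $E_1,\dots,E_N$, the map sending a word to its $N$ transfer matrices is a submersion into $SL(2,\mathbb R)^N$ at $\mathsf w$.

The logarithmic derivative of a transfer matrix with respect to one letter has entries $\pm u^2,\pm u\tilde u,\pm\tilde u^2$, evaluated at that site, where $u,\tilde u$ is a fundamental system of solutions. Hence:

> If $\psi_i,\tilde\psi_i$ are nonzero real solutions at energy $E_i$, then the $N$ products $\psi_i\tilde\psi_i$ are linearly independent on the sites of $\mathsf w$.

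We use (P6) only in §4.

## 3. Proof of Theorem 2

Fix $V$ and $\varepsilon>0$. Let $L$ be large and $\ell=\lceil L^{1/10}\rceil$. Partition $\mathbb Z$ into consecutive blocks $Q_j$ of length $L$ or $L+1$. The sets $Q_j\cup Q_{j+1}$ are called *boxes*.

**Step 1. Localization in every box.** The *center* of an eigenvector is the first site where its modulus is maximal. Call a potential on a box *good* if its eigenvalues are $L^{-3}$-separated and every normalized eigenvector, with center $x$, satisfies
$$|\psi(y)|\le e^{1-|y-x|/\ell}.$$
By (P5), Markov's inequality and $|\psi(x)|^2\ge(2L+2)^{-1}$, the randomly perturbed box is bad with probability less than $1/10$ when $L$ is large.

On each even block, fix the random values so that both boxes containing it have conditional probability at most $1/3$ of being bad. Markov's inequality shows that this is possible. On each odd block we can then choose values that make both boxes containing it good. We obtain $V_1$ with $\|V_1-V\|_\infty\le\varepsilon$ for which all boxes are good.

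**Step 2. Stability.** Let $\|W\|_\infty\le L^{-10}$. Each eigenpair $(\lambda,\psi)$ of a box continues to an eigenpair $(\lambda^W,\psi^W)$ for $V_1+W$. If $x$ is the center of $\psi$, we claim that
$$|\psi^W(y)|\le L^3e^{-|y-x|/\ell}.\tag{3.1}$$

Let $\mathsf D$ be multiplication by $e^{|\cdot-x|/\ell}$. Goodness gives $\|\mathsf D\Pi\mathsf D^{-1}\|=O(L)$ for every eigenprojection $\Pi$ of the box operator $H$. Therefore
$$\|\mathsf D(H-z)^{-1}\mathsf D^{-1}\|=O(L^5)\quad\text{for }|z-\lambda|=L^{-3}/2.$$
Since $W$ commutes with $\mathsf D$, a Neumann series gives the same bound for $H+W$. Integrating over the circle yields
$$|\psi^W(y)\psi^W(x)|\le O(L^2)e^{-|y-x|/\ell}.$$
The eigenprojection has moved by $O(L^{-7})$, so $|\psi^W(x)|^2\ge1/(3L)$. This proves (3.1).

In particular, $\psi^W$ has mass at most $1/L$ outside $I_\psi=[x-\ell^2,x+\ell^2]$.

**Step 3. Moving the eigenvalues.** Divide each block into an even number of intervals with lengths between $3\ell^2$ and $6\ell^2$. By orthonormality, each interval contains the centers of $O(\ell^2)$ box eigenvectors. Color an eigenvector by the parity of its interval and by its rank in a list of the eigenvectors centered there. This uses $N=O(\ell^2)$ colors. Eigenvectors of the same color have disjoint sets $I_\psi$, even if they come from different boxes.

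Put $\delta_k=L^{-10-k}$ and start from $W=0$. For $k=1,\dots,N$ in turn, add to $W$ the function
$$\sum_{\psi\text{ of color }k}s_\psi1_{I_\psi},$$
where $|s_\psi|\le\delta_k$ is chosen so that the current eigenvalue plus $s_\psi$ lies in $\delta_k\mathbb Z$.

By the Hellmann–Feynman formula, this stage moves that eigenvalue by $s_\psi$, up to an error of at most $2\delta_k/L$. All later stages together move it by at most $2\delta_k/L$. At the end $\|W\|_\infty\le L^{-10}$, and every eigenvalue of every box lies in
$$Z=\bigcup_{k\le N}(\delta_k\mathbb Z)^{4\delta_k/L}.$$

**Step 4. The whole line.** Suppose $\operatorname{dist}(E,Z)>\delta_N/L$. By (3.1) and the eigenfunction expansion, every box satisfies
$$|G(x,y)|\le L^{N+20}e^{-L/(3\ell)}<\tfrac14\qquad\text{when }|x-y|\ge L/3.$$
Every site is at distance at least $L/3$ from both ends of some box containing it. So every solution at energy $E$ satisfies
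$$|u(x)|\le\tfrac12\max_{|y-x|\le3L}|u(y)|,$$
and no nonzero solution is polynomially bounded.

The spectrum is the closure of the set of energies admitting such a solution. Hence $\sigma(V_1+W)\subset Z^{\delta_N/L}$. Inside a fixed bounded interval, this closed set has measure $O(N/L)\to0$. This proves (a).

For (b), first approximate $f$ by a locally constant function. Define the blocks and their parity by halving the gaps given by (P4) with $M=2L$. Every choice above depends only on a bounded neighborhood, in which finitely many patterns occur. Make the same choice for the same pattern. The resulting potentials come from a locally constant function, and all their spectra lie in the same set $Z^{\delta_N/L}$. ∎

## 4. Transparent bands

From now on $\alpha$ is fixed. Let $\Omega$ be the circle with each point $\theta\in\mathbb Z\alpha$ doubled into its left and right limits $\theta^-,\theta^+$. With the rotation $T$, this is the Sturmian subshift, which is minimal and uniquely ergodic. Integrals over $\Omega$ use the invariant measure. "Hölder" refers to the usual symbolic metric, in which the distance from $T^n0^-$ to $T^n0^+$ decays exponentially in $|n|$.

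A Hölder function is a sum of step functions, the $n$-th of which has $O(n)$ jumps and is exponentially small. It therefore has bounded variation on the circle. The Denjoy–Koksma inequality gives
$$\Big|\sum_{n=0}^{q-1}\varphi(T^n\omega)-q\int\varphi\Big|\le C\|\varphi\|_{\text{Hölder}}\tag{4.1}$$
for every continued fraction denominator $q$ of $\alpha$.

**Definition.** Let $g$ be Hölder. An interval $B=[e-w,e]$ with $w>0$ is *transparent* for $g$ if, for $E$ in its interior, there are $P(\omega,E)\in SL(2,\mathbb R)$ and $\phi(\omega,E)\in\mathbb R$ such that:

- **(T1)** $P(T\omega,E)A(E-g(\omega))P(\omega,E)^{-1}$ is the rotation by $\phi(\omega,E)$.
- **(T2)** $P$ and $\phi$ are smooth in $E$. They and their $E$-derivatives are Hölder in $\omega$, locally uniformly in $E$.
- **(T3)** The function $k(E)=\int\phi(\cdot,E)$ satisfies $k'(E)=h(E)(E-e+w)^{-1/2}$, where $h\not\equiv0$ is holomorphic near $[e-w,e)$.

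**Proposition 3.** *Let $v$ be locally constant on $\Omega$. Let $O_1,\dots,O_N$ be disjoint bounded open intervals which cover $\Sigma(v)$ and each meet it. There are Hölder functions $g$, arbitrarily close to $v$ in the uniform norm, with transparent intervals $B_i=[e_i-w_i,e_i]\subset O_i$ of distinct lengths, such that*
$$\Sigma(g)\subset\bigcup_i\big(O_i\cap(-\infty,e_i]\big).$$

*Proof.* We build a chain of identical, weakly coupled defects and tune it until it is exactly reflectionless. After a small change of $v$ on a clopen tower, we may assume that its potentials contain a word $\mathsf w$ as in (P6). By minimality, $\mathsf w$ occurs with bounded gaps.

**Step 1. One defect.** Fix $V=v_{\omega_0}$ and put
$$V^*=V+s1_{[-n_0,n_0]}+s'1_{\{1\}}.$$
Here $s>0$ is arbitrarily small, $n_0$ is large and $|s'|\ll s$. Finitely supported approximate eigenvectors of $H_V$ show that $\sigma(V^*)$ has a point within $s/2$ of $\max(\Sigma(v)\cap O_i)+s$. The essential spectrum is still $\Sigma(v)$. Hence
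$$p_i=\max(\sigma(V^*)\cap O_i)$$
is a simple isolated eigenvalue. Let $\psi_i$ be its real normalized eigenvector.

Let $V^*_\pm$ be the restrictions of $V^*$ to $\pm n\ge1$. A given number is an eigenvalue for $V_+^*$ for at most one value of $s'$. We may therefore assume that $V_+^*$ and $V_-^*$ have no common eigenvalue. Then $\psi_i(0)\ne0$ and $p_i\notin\sigma(V_\pm^*)$. Fix $\rho>0$ such that
$$\operatorname{dist}\big(p_i,\ \Sigma(v)\cup\sigma(V^*_+)\cup\sigma(V^*_-)\big)\ge4\rho\quad\text{for all }i.$$

Let $m_\pm(E)$ be the diagonal Green functions of $V^*_\pm$ at $\pm1$. The reciprocal of the Green function of $V^*$ at $(0,0)$ is
$$F(E)=V^*(0)-E-m_+(E)-m_-(E).$$
Thus $F(p_i)=0$ and $F'(p_i)=-\psi_i(0)^{-2}$.

**Step 2. Cells.** In the rest of this proof $M\to\infty$, and constants are independent of $M$. Take markers from (P4). Move each to the next site around which the potential agrees with $V$ on $[-n_1,n_1]$. By minimality, if $n_1\to\infty$ slowly enough, the new gaps are $M+o(M)$. Add a copy of $V^*-V$ at each marker.

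The word strictly between two consecutive markers is a *cell*. For each $M$ there are finitely many cells. We shall alter them by at most $\rho$ in the uniform norm, allowing complex alterations. By (P2), their resolvents are then bounded by $1/\rho$ on the discs $|E-p_i|\le\rho$.

For a cell on the sites $1,\dots,\ell$, with operator $H$, put
$$l(E)=G(1,1),\qquad r(E)=G(\ell,\ell),\qquad\gamma(E)=G(1,\ell)=\pm\det(H-E)^{-1}.$$
Suppose the alteration is $o(1)$ outside the middle third of the cell. Then (P3) and the resolvent identity give, uniformly on these discs,
$$l=m_++o(1),\quad r=m_-+o(1),\quad|\gamma|\le e^{-c_0M},\quad\gamma'/\gamma=O(M),\tag{4.2}$$
with $c_0>0$.

**Step 3. Equal couplings.** We have $\log|\gamma(p_i)|=-\operatorname{Tr}\log|H-p_i|$. Approximate the logarithm by polynomials and use unique ergodicity. This shows that $M^{-1}\log|\gamma(p_i)|$ converges, uniformly over the unaltered cells. We can therefore choose $\Gamma_i>0$ such that
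$$\log\Gamma_i=\log|\gamma(p_i)|+o(M)\quad\text{for all cells},$$
and such that the numbers $t_i=\Gamma_i\psi_i(0)^2$ are distinct. They are exponentially small in $M$.

Adding $W$ on one copy of $\mathsf w$ changes $\log\gamma(p_i)$ by $-\log\det(1+WG)$, a determinant of fixed size. The differential at $W=0$ is the matrix $(-G(n,n;p_i))_{i,n}$. Each row is a product of two solutions with Wronskian $\pm1$. By (P6) and compactness of the set of unit initial conditions, some $N\times N$ minor is bounded away from zero, uniformly. The map is also holomorphic and bounded on a ball of fixed radius.

By the inverse function theorem, any $o(1)$ change of $(\log|\gamma(p_i)|)_i$ is thus achieved by an $o(1)$ alteration of one copy of $\mathsf w$.

The number of disjoint copies of $\mathsf w$ in a cell is at least a constant times $M$. Reserve three of them: one at a fixed distance from each end, and one near the middle. Alter the others one after another, each contributing an equal share of the required $o(M)$ correction. After an alteration of uniform size $o(1)$, we have $|\gamma(p_i)|=\Gamma_i$ for every cell and every $i$.

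**Step 4. Control parameters.** On the left reserved copy,
$$\frac{\partial l(p_i)}{\partial V(n)}=-G(1,n)^2=-\frac{\psi_i(n)^2}{\psi_i(0)^2}+o(1).$$
By (P6), this matrix has rank $N$, uniformly. The same holds for $r$ on the right copy. By (P3), the dependence of $l$ on the middle and right copies is $o(1)$, and similarly for $r$.

Choose $N$ suitable sites in each reserved copy. The map from these $3N$ values to $(l(p_i),\log\gamma(p_i),r(p_i))_i$ then has a uniformly invertible differential, since it is block triangular up to $o(1)$. For $a,b\in\mathbb C^N$ in a polydisc of fixed radius, we can consequently arrange that
$$\gamma(p_i)^2=\Gamma_i^2(1+a^i),\qquad l(p_i)=m_+(p_i)-\Gamma_ib^i,\qquad r(p_i)=m_-(p_i).\tag{4.3}$$

The alteration is holomorphic in $(a,b)$ and real for real $(a,b)$. It is $O(|a|)+o(1)$ in the middle. It is $o(1)$ near the ends, because $l(p_i)$ and $r(p_i)$ change by only $o(1)$. Thus (4.2) holds.

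**Step 5. Exact tuning.** Number the markers along an orbit by $j\in\mathbb Z$. Give the cell following marker $j$ the parameters $(a_j,b_j)$. Eliminating the cells from the eigenvalue equation leaves a recurrence for the values $u_j$ of a solution at the markers:
$$\gamma_ju_{j+1}+\gamma_{j-1}u_{j-1}=F_ju_j,\qquad F_j=V^*(0)-E-l_j-r_{j-1}.\tag{4.4}$$

We now suppress the index $i$; the $N$ systems below are solved together. Put $E=p-tz$. By (4.2) and (4.3), for $|z|<10$,
$$F_j/\Gamma=z+b_j+o(1),\qquad\gamma_j^2/\Gamma^2=1+a_j+o(1).$$
The errors are holomorphic in $z$ and in the parameters of cells $j-1$ and $j$. In terms of $x_j=\gamma_ju_{j+1}/(\Gamma u_j)$, equation (4.4) reads
$$x_j+\frac{\gamma_{j-1}^2}{\Gamma^2x_{j-1}}=\frac{F_j}{\Gamma}.\tag{4.5}$$

Let $\mathcal W$ be the Banach algebra of real Laurent series $y=\sum y_k\zeta^k$ with norm $\sum2^{|k|}|y_k|$. Substitute $z=\zeta+\zeta^{-1}$, which has norm $4$. We seek $x_j=\zeta+y_j$ with $y_j\in\mathcal W$ and with $a_j,b_j$ real. Let $Y_j$ collect $(y_j,a_j,b_j)$ for all $i$. Then (4.5) becomes
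$$y_j-\zeta^{-2}y_{j-1}+\zeta^{-1}a_{j-1}-b_j=\mathcal N_j(Y_{j-1},Y_j).\tag{4.6}$$
The map $\mathcal N_j$ depends only on the cells $j-1$ and $j$, and $\mathcal N_j(0)=o(1)$. By Cauchy's estimates, its Lipschitz constant on a small ball of radius $\varrho$ is $O(\varrho)+o(1)$.

The left side of (4.6) can be inverted explicitly. For a bounded right side $\xi_j=\sum_k\xi_{j,k}\zeta^k$, set
$$y_{j,k}=\sum_{n\ge0}\xi_{j-n,k+2n}\quad(k\ge1),\qquad y_{j,k}=-\sum_{n\ge1}\xi_{j+n,k-2n}\quad(k\le0).$$
This solves the equations for all powers of $\zeta$ except $\zeta^0$ and $\zeta^{-1}$. Those two equations determine $b_j$ and $a_{j-1}$. The solution satisfies
$$\|Y_j\|\le C\sum_n4^{-|n|}\|\xi_{j+n}\|.\tag{4.7}$$
For small $\varrho$ and large $M$, the contraction principle gives a solution of (4.6) with $\sup_j\|Y_j\|=o(1)$. The construction commutes with shifts.

Suppose two sequences of cells agree for $|j|\le n$. By (4.7), the number $d=\sup_j2^{-|j|}\|Y_j-Y_j'\|$ satisfies $d\le d/2+C2^{-n}$. Hence the solution depends in a Hölder way on $\omega$. The tuned potentials therefore come from a Hölder function $g$, with $\|g-v\|_\infty\le2s+o(1)$.

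**Step 6. Transparency.** We show that $B=[p-2t,p+2t]$ is transparent. For $1/2<|\zeta|<2$, let $\psi$ be the solution for $g_\omega$ determined by the $x_j(\zeta)$, normalized to equal $1$ at the last marker at or before site $0$. Put $\mathbf u(\omega,\zeta)=(\psi(0),\psi(-1))^{\mathsf T}$. Then
$$A(E-g(\omega))\mathbf u(\omega,\zeta)=\lambda(\omega,\zeta)\mathbf u(T\omega,\zeta).$$
Here $\lambda=\Gamma x_j/\gamma_j$ if site $1$ is marker $j+1$, and $\lambda=1$ if site $1$ is not a marker. Both $\mathbf u$ and $\lambda$ are holomorphic in $\zeta$, real for real $\zeta$, and Hölder in $\omega$.

For $\zeta=e^{\mathrm i\vartheta}$ with $0<\vartheta<\pi$, we have $\operatorname{Im}x_j=(1+o(1))\sin\vartheta>0$, because $y_j$ has real coefficients. At the site after marker $j$, the solution equals $-(l_j+\Gamma x_j)u_j$. Constancy of the Wronskian then shows that the matrix $(\operatorname{Re}\mathbf u,\operatorname{Im}\mathbf u)$ has positive determinant. Normalize it to have determinant one and call the result $P^{-1}$. Then (T1) and (T2) hold with $\phi=-\arg\lambda$.

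Put $\Lambda(\zeta)=\int\zeta\,\partial_\zeta\lambda/\lambda$. Then
$$dk/d\vartheta=-\tfrac12\big(\Lambda(\zeta)+\Lambda(1/\zeta)\big),$$
which is a holomorphic function of $z$ near $[-2,2]$. It is not identically zero. Indeed, $x_j$ has winding number one on the unit circle and $\gamma_j$ has winding number zero, so the mean of $\Lambda$ on that circle is the frequency of the markers. Since $dE/d\vartheta=\sqrt{4t^2-(E-p)^2}$, (T3) follows.

**Step 7. No spectrum above the band.** By (P2), $\Sigma(g)\subset\sigma(V^*)^{o(1)}$. It remains to exclude $p+2t<E\le p+\rho$.

For these energies, $H_{g_\omega}-E$ is invertible if its Schur complement $\mathcal F(E)$ on the markers is invertible. This is the Jacobi matrix with diagonal entries $F_j$ and off-diagonal entries $-\gamma_j$. Differentiating the Schur complement formula gives $\mathcal F'(E)\le-1$. At $E=p+2t$ we have $\zeta=-1$ and $x_j<0$, so (4.5) gives
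$$\langle u,\mathcal F(p+2t)u\rangle=\sum_j\frac{|\Gamma x_ju_j-\gamma_ju_{j+1}|^2}{\Gamma x_j}\le0\qquad(u\in\ell^2).$$
Hence $\mathcal F(E)\le-(E-p-2t)$ is invertible. ∎

## 5. Freezing eigenvalues with a cavity

Fix $f\in C(\mathbb T)$, viewed also as a function on $\Omega$, and fix $\varepsilon>0$. By §3 and Proposition 3, there are a Hölder function $g$ and a finite union $\mathcal C$ of disjoint compact intervals such that
$$\|g-f\|_\infty<\varepsilon,\qquad\Sigma(g)\subset\mathcal C,\qquad|\mathcal C|<\varepsilon.$$
The $i$-th interval of $\mathcal C$ ends in a transparent band $[e_i-w_i,e_i]$, and the $w_i$ are distinct. We use the letters $P,\phi,k$ on all the bands at once. Fix $\kappa>0$ smaller than every $w_i$ and every $|w_i-w_j|$ with $i\neq j$.

**Lemma 4.** *If $K\subset\bigcup_i(e_i-\kappa,e_i)$ is compact, then $k',k'',\dots$ span a dense subspace of $C(K)$.*

*Proof.* Suppose a nonzero real measure $\mu$ annihilates these functions. Let $\mu_i$ be its nonzero restrictions to the bands. The function
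$$\Phi_i(y)=\int k'(E-y)\,d\mu_i(E)$$
is analytic near $[0,y_i)$, where
$$y_i=\min\operatorname{supp}\mu_i-(e_i-w_i)\in(w_i-\kappa,w_i).$$
The $y_i$ are distinct, and $\sum_i\Phi_i$ vanishes near $0$. So for the index with the smallest $y_i$, the function $\Phi_i$ extends holomorphically across $y_i$, and the extension is real on the real axis.

Translate energies so that $e_i-w_i=0$. Take imaginary parts of the boundary values of the integral, in the sense of distributions. By (T3),
$$\int_{E<y}h(E-y)(y-E)^{-1/2}\,d\mu_i(E)=0\quad\text{for almost all }y\text{ near }y_i.$$
Near $y_i$, the left side is the convolution of $\mu_i$ with a compactly supported integrable function whose support starts at $0$. Titchmarsh's convolution theorem says that the left endpoints of supports add. The support of the convolution therefore starts at $y_i$, a contradiction. ∎

We now define a parameter space that records both the filling of the jumps of $g$ and motion along the lattice. Let $X$ be $\Omega\times[0,1]$ with an extra arc attached, running from $(0^-,0)$ to $(0^+,0)$. For $x=(\omega,\tau)$, put $g_x=g_\omega$. On the arc, put $\tau=0$ and let $g_x$ interpolate linearly between $g_{0^-}$ and $g_{0^+}$.

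A *convoy* is a continuous family $(W_x)_{x\in X}$ of potentials, supported in a fixed finite set, such that
$$W_{(\omega,1)}(n+1)=W_{(T\omega,0)}(n).\tag{5.1}$$
Thus a convoy moves one site to the right as $\tau$ goes from $0$ to $1$. Put
$$S(W)=\overline{\bigcup_{x\in X}\sigma(g_x+W_x)},\qquad\mathcal C_c=\mathcal C+[0,c].$$
Each $g_x+W_x$ has essential spectrum $\Sigma(g)$.

**Proposition 5.** *Let $W$ be a convoy, $c\ge\kappa$ and $\eta>0$. There is a convoy $W'$ such that $0\le W'-W\le c$, the supports of $W$ and $W'-W$ are disjoint, and*
$$|S(W')\setminus\mathcal C_{c-\kappa}|\le|S(W)\setminus\mathcal C_c|+\eta.$$

*Proof.* Choose a finite union $K$ of compact intervals in the interior of $\mathcal C_c\setminus\mathcal C_{c-\kappa}$ which omits measure at most $\eta/3$ of that set. Then
$$K\cap\Sigma(g)=\emptyset,\qquad K-c\subset\bigcup_i(e_i-\kappa,e_i).$$
Implied constants below depend only on $g,c,K$, unless stated otherwise. We choose parameters in the order $\beta,D,r,\delta,m,R$. The numbers $\beta,\delta$ are small, the others are large integers, and $m,R$ are continued fraction denominators of $\alpha$.

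For an integer interval $I$, let $\chi_I^\tau=(1-\tau)1_I+\tau1_{I+1}$. Let $I_1,\dots,I_r$ be disjoint intervals of length $m$ inside $[D+3,D+R-3]$. We will set
$$W'_x=W_x+c\chi^\tau_{[D,D+R)}-\sum_{j=1}^rd_j(x)\chi^\tau_{I_j},\qquad d_j(x)=j\delta-\frac{b_j(x)}m.\tag{5.2}$$
The functions $b_j$ will be continuous, bounded independently of $m$ and $R$, and will satisfy $b_j(\omega,1)=b_j(T\omega,0)$. For small $\delta$ and large $m$, this defines a convoy with $0\le W'-W\le c$.

**Step 1. Energies outside $\mathcal C_c$.** Consider a window of length $D/2$ of $g_x+W'_x$. If it misses $[D,D+R]$, it is a window of $g_x+W_x$. Otherwise it is $o(1)$-close, as $D\to\infty$, to a window of some $g_\omega+U$ with $0\le U\le c$. By (P1) and (P2),
$$S(W')\subset(S(W)\cup\mathcal C_c)^{o(1)}.$$
For large $D$, whatever the later choices, it follows that
$$|S(W')\setminus\mathcal C_c|\le|S(W)\setminus\mathcal C_c|+\eta/3.$$
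It remains to arrange that $|S(W')\cap K|\le\eta/3$.

**Step 2. Lifting angles.** Directions in $\mathbb R^2$ are angles modulo $\pi$. Lift the actions of $A(t)$ and $P(\omega,E)$ to homeomorphisms $\hat A(t)$ and $\hat P(\omega,E)$ of $\mathbb R$, continuously in the parameters. This is possible because $\Omega$ is totally disconnected. After adding a locally constant multiple of $\pi$ to $\phi$, the lifted product in (T1) is translation by $\phi$.

For $E\in K$, the cocycle of $g$ is uniformly hyperbolic. Choose continuous lifts $u,s$ of its unstable and stable directions, with $u<s<u+\pi$. Then
$$\hat A(E-g(\omega))u(\omega,E)=u(T\omega,E)+\pi\nu(\omega,E),$$
where $\nu$ is a locally constant integer. The same identity holds for $s$, with the same $\nu$.

For a potential $U$ asymptotic to $g_\omega$ at both ends, propagate the angle of $(\psi(n),\psi(n-1))$ by
$$\vartheta_{n+1}=\hat A(E-U(n))\vartheta_n-\pi\nu(T^n\omega,E).$$
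Let $\vartheta_n^-$ be the angle of the solution decaying at $-\infty$, lifted to be asymptotic there to $u(T^n\omega,E)$. Define $\vartheta_n^+$ at $+\infty$ in the same way, using $s$. For our families of potentials these angles are continuous in the parameters, by stability of the hyperbolic splitting.

On the arc we may use either $\omega=0^-$ or $\omega=0^+$. For large $D$, both choices give the same $\vartheta_n^\pm$ for $n\ge D$. Indeed, the sum
$$\sum_n\big(\nu(T^n0^+,E)-\nu(T^n0^-,E)\big)$$
has finitely many nonzero terms, and it vanishes because it is the sum of all jumps of a step function on the circle.

Write $\hat P_n=\hat P(T^n\omega,E-c)$ and define
$$\Theta'(x,E)=\hat P_{D+1}\vartheta^-_{D+1}-\hat P_{D+1}\vartheta^+_{D+1}$$
for the potential $g_x+W'_x$. On the arc, interpolate linearly between the expressions given by the two choices of $\hat P_{D+1}$. For $E\in K$,
$$E\in\sigma(g_x+W_x')\ \Longrightarrow\ \Theta'(x,E)\in\pi\mathbb Z.\tag{5.3}$$
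Let $\Theta$ be the same function with the last sum in (5.2) omitted. It is continuous on $X\times K$.

**Step 3. The phase of the cavity.** Consider $\Theta$ at $x=(\omega,\tau)$. In the coordinates $\hat P_n$, each step inside the cavity is translation by $\varphi(T^n\omega,E)$, where
$$\varphi(\omega,E)=\phi(\omega,E-c)-\pi\nu(\omega,E).$$
So $\Theta$ can equally be evaluated at site $D+2$. Together with (5.1), this gives
$$\Theta((\omega,1),E)=\Theta((T\omega,0),E).\tag{5.4}$$
We also obtain
$$\Theta=\hat P_{D+1}\vartheta^-_{D+1}+\sum_{n=D+1}^{D+R-1}\varphi(T^n\omega,E)-\hat P_{D+R}\vartheta^+_{D+R}.\tag{5.5}$$

The first term in (5.5) is independent of $R$. The last is a fixed continuous function of $(T^{D+R}\omega,\tau,E)$. Put $\bar\varphi(E)=\int\varphi(\cdot,E)$. By (4.1), the middle term minus $R\bar\varphi(E)$ is bounded, together with its $E$-derivative, independently of $R$.

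On the arc, the potential to the right of $D$ differs from that at $(0^-,0)$ by a sequence whose $\ell^1$ norm is exponentially small in $D$. Translations do not amplify errors. For large $D$, formula (5.5) thus holds on the arc up to an error $\beta$, uniformly in $R$, with $\omega=0^-$ and with the last term evaluated at $(0^-,0)$.

Now fix $D$. By the Arzelà–Ascoli theorem, all the functions
$$\Psi_x=\Theta(x,\cdot)-R\bar\varphi$$
lie within $\beta$ of a compact subset of $C(K)$ that does not depend on $R$.

**Step 4. Choosing the controls.** Take a finite $\beta$-net of this compact set. By Lemma 4, for some $r$ each member of the net is at distance less than $\beta$ from a linear combination of $k'(\cdot-c),\dots,k^{(r)}(\cdot-c)$. Replace derivatives by finite differences. For all small $\delta$, the same then holds for the functions $k'(\cdot-c+j\delta)$, $1\le j\le r$. Fix such a $\delta$ with $r^2\delta\le\beta$.

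A partition of unity subordinate to the $3\beta$-balls around the net gives coefficients $b_j(x)$, continuous as functions of $\Psi_x$, such that
$$\Big|\Psi_x(E)-\sum_{j=1}^rb_j(x)k'(E-c+j\delta)\Big|\le4\beta\quad\text{on }X\times K.\tag{5.6}$$
They are bounded by a number $\bar b$ independent of $m$ and $R$. By (5.4), they satisfy $b_j(\omega,1)=b_j(T\omega,0)$.

**Step 5. Cancellation.** Take $m>\bar b/\delta$, so that $0<d_j<(r+1)\delta$. On $I_j$, use the coordinates $\hat P(T^n\omega,E-c+d_j)$, in which the steps are again translations. The changes of coordinates and the fractional end sites contribute a total error $O(r^2\delta)=O(\beta)$. On the arc there is a further error $O(\beta)$, as in Step 3. Hence
$$\Theta'-\Theta=\sum_j\sum_{n\in I_j}\big[\phi(T^n\omega,E-c+d_j)-\phi(T^n\omega,E-c)\big]+O(\beta).$$

The difference $\phi(\cdot,E-c+d_j)-\phi(\cdot,E-c)$ has Hölder norm $O(d_j)$. By (4.1) and Taylor's formula, the $j$-th inner sum equals
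$$m\big[k(E-c+j\delta)-k(E-c)\big]-b_j(x)k'(E-c+j\delta)+O(r\delta+\bar b^2/m).$$
Fix $m$ so large that $r\bar b^2/m\le\beta$. By (5.6), the dependence on $x$ cancels:
$$\Theta'(x,E)=R\bar\varphi(E)+Q(E)+O(\beta),$$
where $Q$ is continuous and independent of $x$ and $R$.

By (5.3), every point of $S(W')$ in the interior of $K$ satisfies
$$\operatorname{dist}\big(R\bar\varphi(E)+Q(E),\pi\mathbb Z\big)\le O(\beta).\tag{5.7}$$
On each component of $K$, the function $\bar\varphi$ is analytic and nonconstant, by (T3). The Riemann–Lebesgue lemma shows that $R\bar\varphi+Q$ becomes equidistributed modulo $\pi$ on $K$ as $R\to\infty$. So the set (5.7) has measure $O(\beta)$ for large $R$. The implied constant depends only on $g,c,K$, so a sufficiently small initial choice of $\beta$ completes the proof. ∎

## 6. Proof of Theorem 1

**A convoy with small spectrum.** Choose $\kappa$ so that $2\varepsilon/\kappa$ is an integer. Start from the zero convoy and apply Proposition 5 with
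$$c=2\varepsilon,\ 2\varepsilon-\kappa,\ \dots,\ \kappa,$$
with errors summing to $\varepsilon$. The added pieces have disjoint supports. We obtain a convoy with $0\le W\le2\varepsilon$ and
$$|S(W)|\le|\mathcal C|+|S(0)\setminus\mathcal C_{2\varepsilon}|+\varepsilon.$$

Each $g_x$ is $\varepsilon$-close to the potential of $f$ with the same phase. By (P1), $S(0)\subset\Sigma(f)^\varepsilon$. Also by (P1), the translate $\Sigma(f)+\varepsilon$ lies in $\mathcal C_{2\varepsilon}\cap\Sigma(f)^\varepsilon$. Therefore
$$|S(W)|\le2\varepsilon+|\Sigma(f)^\varepsilon|-|\Sigma(f)|.\tag{6.1}$$
The right side tends to zero with $\varepsilon$, because $\Sigma(f)$ is compact. Since $S(W)$ is also compact, Theorem 1 follows from (P1) and the next lemma.

**Lemma 6.** *For every $\eta>0$ there is $f'\in C(\mathbb T)$ with $\|f'-f\|_\infty\le3\varepsilon+\eta$ and $\Sigma(f')\subset S(W)^\eta$.*

*Proof.* Identify $\theta\in\mathbb Z\alpha$ with $\theta^+\in\Omega$. Extend $W$ to all $\tau\ge0$ by
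$$W_{(\omega,\tau+1)}(n+1)=W_{(T\omega,\tau)}(n).$$
This extension is continuous by (5.1), and $\sigma(g_\omega+W_{(\omega,\tau)})\subset S(W)$ for all $\tau$.

We choose $n_0$ large, then $q$ large, then $\xi>0$ small. Below, $o(1)$ denotes quantities that these choices make arbitrarily small. The interval $[-n_0,n_0]$ should contain the supports of all $W_x$, $x\in X$. Let $q$ be a continued fraction denominator with $q\alpha\equiv d\pmod1$, where $d=\operatorname{dist}(q\alpha,\mathbb Z)$. Every other denominator has this property. For small $\xi$,
$$\operatorname{dist}(j\alpha,\mathbb Z)>d+\xi\qquad(0<j<q).\tag{6.2}$$

Let $U=[u,u+d)$ contain $0$ in its interior, with $u\notin\mathbb Z\alpha$. Define a finitely supported potential $\Phi(\theta)$ for each $\theta\in\mathbb T$:

- Outside $U$, put $\Phi(\theta)=0$.
- On $[u,u+\xi)$, put $\Phi(\theta)=W_{(u,\tau)}$, with $\tau$ decreasing linearly from $q$ to $0$.
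- On $[-\xi,0)$, put $\Phi(\theta)=W_x+(g_x-g_{0^-})1_{[-n_0,n_0]}$, with $x$ traversing the arc from $(0^-,0)$ to $(0^+,0)$.
- On the rest of $U$, put $\Phi(\theta)=W_{(\theta,0)}$.

Set
$$\tilde f(\theta)=g(\theta)+\sum_n\Phi(\theta-n\alpha)(n).$$
Its potentials are
$$\tilde f_\theta=g_\theta+\sum_j\Phi(\theta+j\alpha)(\cdot-j).\tag{6.3}$$

*The spectrum.* By (6.2), visits of an orbit to $U$ are more than $q$ apart. After a visit to $[u,u+\xi)$, the orbit reaches $[u+d,u+d+\xi)$ in $q$ steps. By (6.2), it then needs at least $q$ further steps to reach $U$. Consequently, the supports of the summands in (6.3) are at least $q-2n_0$ apart.

A window of length $q/2$ therefore meets at most one of these supports. In each of the four cases defining $\Phi$, the window is $o(1)$-close to a window of some $g_\omega$, $g_\omega+W_{(\omega,\tau)}$ or $g_x+W_x$. All these potentials have spectrum in $S(W)$. By (P2),
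$$\sigma(\tilde f_\theta)\subset S(W)^{o(1)}.$$
The same local description gives $\|\tilde f-f\|_\infty\le3\varepsilon+o(1)$.

*The jumps.* The function $\tilde f$ is right-continuous and has left limits. The jumps of $\Phi$ at the two ends of $U$ contribute to the jump of $\tilde f$ at $u+n\alpha$ the amount
$$W_{(u,q)}(n)-W_{(u+q\alpha,0)}(n-q)=0.$$
The jump of $\Phi$ at $0$ is $-(g_{0^+}-g_{0^-})1_{[-n_0,n_0]}$. It cancels the jumps of $g$ at the points $n\alpha$ with $|n|\le n_0$. All other jumps of $g$ are $o(1)$.

All other jumps of $\Phi$ are also $o(1)$, because $U$ is short and $W$ is continuous at $(0^\pm,0)$. For any $\theta$, only a bounded number of indices $n\in[-n_0,q+n_0]$ have $\theta-n\alpha\in\overline U$. Thus every jump of $\tilde f$ is $o(1)$, uniformly.

It follows that $\tilde f$ is uniformly $o(1)$-close to a continuous function $f'$. By (P1), $f'$ has the required properties. ∎

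## References

[A] A. Avila, *On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators*, Comm. Math. Phys. 288 (2009).

[ABD] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).

[AD05] A. Avila, D. Damanik, *Generic singular spectrum for ergodic Schrödinger operators*, Duke Math. J. 130 (2005).

[AD26] A. Avila, D. Damanik, *Pure point spectrum is generic*, arXiv:2606.12121.

[ADZ] A. Avila, D. Damanik, Z. Zhang, *Singular density of states measure for subshift and quasi-periodic Schrödinger operators*, Comm. Math. Phys. 330 (2014); arXiv:1304.0519.

[AK] A. Avila, R. Krikorian, *Reducibility or nonuniform hyperbolicity for quasiperiodic Schrödinger cocycles*, Ann. of Math. 164 (2006).

[CDFG] J. Chaika, D. Damanik, J. Fillman, P. Gohlke, *Zero measure spectrum for multi-frequency Schrödinger operators*, J. Spectr. Theory 12 (2022); arXiv:2009.11946.

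[CGK] J.-M. Combes, F. Germinet, A. Klein, *Generalized eigenvalue-counting estimates for the Anderson model*, J. Stat. Phys. 135 (2009).

[DKS] F. Delyon, H. Kunz, B. Souillard, *One-dimensional wave equations in disordered media*, J. Phys. A 16 (1983).

[DL] D. Damanik, D. Lenz, *A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem*, Duke Math. J. 133 (2006); and *Zero-measure Cantor spectrum for Schrödinger operators with low-complexity potentials*, J. Math. Pures Appl. 85 (2006).

[KS] H. Kunz, B. Souillard, *Sur le spectre des opérateurs aux différences finies aléatoires*, Comm. Math. Phys. 78 (1980).

[L] Y. Last, *Zero measure spectrum for the almost Mathieu operator*, Comm. Math. Phys. 164 (1994).

[M] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Comm. Math. Phys. 177 (1996).
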